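\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand\oo{\mathcal O}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\F{\mathcal F}
\newcommand\W{\mathcal W}
\newcommand\ZZ{\mathcal Z}
\newcommand\Mb{\overline M}
\newcommand\Pic{\mathrm{Pic}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\Res{\mathrm{Res}}
\newcommand\rk{\operatorname{rk}}

\title{The non-divisorial components of the Gieseker-Petri locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We find all the irreducible components of codimension at least $2$ of the Gieseker-Petri locus in every genus $g\geq 2\cdot 10^6$. They are the Brill-Noether loci $M^r_{g,d}$ with $2\leq-\rho\leq\min\{r-1,g-d\}$. The main step is to show that $M^r_{g,d}$ is irreducible of codimension $-\rho$ whenever $0<-\rho\leq g/2000$.
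\end{abstract}
\maketitle

\section{Introduction}
A smooth complex curve $C$ of genus $g$ belongs to the Gieseker-Petri locus $GP_g\subsetneq M_g$ if the Petri map
$\mu_{0,L}:H^0(L)\otimes H^0(\omega_C\otimes L^\vee)\to H^0(\omega_C)$
has a kernel for some line bundle $L$. By Serre duality, $GP_g$ is the union, for $r\geq1$ and $d\leq g-1$, of the closed sets
$$GP^r_{g,d}:=\{[C]\,\vert\,\mu_{0,L}\textrm{ is not injective on }V\otimes H^0(\omega_C\otimes L^\vee)\textrm{ for some }(L,V)\in G^r_d(C)\}.$$
If $\rho=\rho(g,r,d):=g-(r+1)(g-d+r)$ is negative, this set is the Brill-Noether locus $M^r_{g,d}$ of curves with a $g^r_d$.

It had been conjectured that $GP_g$ is a divisor. Lelli-Chiesa \cite{LC} disproved this by means of the codimension $2$ locus $M^3_{18,16}$, and suggested that there are counterexamples in infinitely many genera. We list all of them in large genus. Call the triple $(g,r,d)$, or the locus $M^r_{g,d}$, \emph{admissible} if
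$$2\leq-\rho(g,r,d)\leq\min\{r-1,\,g-d\}.$$

\begin{thm}\label{main}
\begin{itemize}
\item[(i)] If $g\geq2\cdot10^6$, the irreducible components of $GP_g$ that are not divisors are exactly the admissible loci $M^r_{g,d}$. These loci are pairwise distinct, and $M^r_{g,d}$ has codimension $-\rho(g,r,d)$.
\item[(ii)] In any genus, each non-divisorial component of $GP_g$ lies in an admissible locus, and each admissible locus contains a component of $GP_g$. An admissible locus with $-\rho\leq g/2000$ is itself a component, of codimension $-\rho$.
\end{itemize}
\end{thm}

For $g\geq 2\cdot10^6$, the components of codimension $c\geq2$ thus correspond bijectively to the factorizations $g+c=ab$ with $a\geq c+2$ and $b\geq a+c-1$. These inequalities force $g\geq2(c+1)^2$, so that $c\leq\sqrt{g/2}-1$. For every $c\geq1000$ the bound is attained by $M^{c+1}_{g,g-c}$ in genus $g=2(c+1)^2$. For $c=2$ the same formula returns $M^3_{18,16}$.

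Most of the work lies in the following statement, which does not need admissibility.

\begin{thm}\label{irr}
Let $r\geq1$ and $d\leq g-1$. If $0<-\rho(g,r,d)\leq g/2000$, then $M^r_{g,d}$ is irreducible of codimension $-\rho(g,r,d)$ in $M_g$.
\end{thm}

Let us compare this with earlier work. Steffen \cite{St} proved that every component of $M^r_{g,d}$ has codimension at most $-\rho$. Equality holds for $\rho\geq-2$, and for $\rho=-3$ if $g\geq12$ \cite{EH2,Ed}. Pflueger \cite{Pf} and Teixidor i Bigas \cite{Te} constructed one component of the expected codimension in a wide range. Irreducibility is classical for $r=1$. It is due to Eisenbud and Harris \cite{EH2} for $\rho=-1$, and it was studied for $r=2$ in \cite{CK,HT}. Haburcak and Teixidor i Bigas \cite{HT} showed that $M^r_{g,g-1}$ is reducible for $g=\binom{r+2}2$ and $r\geq3$. In these examples $-\rho<g$, so the range of Theorem \ref{irr} is optimal up to the constant. Finally, Auel, Haburcak and Knutsen \cite{AHK} determined which Brill-Noether loci are maximal among Brill-Noether loci.

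Section \ref{two} shows that admissibility is necessary, by extending arguments of Bruno and Sernesi \cite{BS} and of \cite{LC}. Section \ref{three} produces a curve in each admissible locus near which $GP_g=M^r_{g,d}$. It follows the strategy of \cite{LC} and uses the $K3$ surfaces of \cite{AHK}. The rest of the paper proves Theorem \ref{irr}. In Section \ref{four} the stable cohomology of $M_g$ is used to degenerate an \emph{arbitrary} component of $M^r_{g,d}$ to a general curve with one small singularity. The limit sheaf may have weight quadratic in $\rho$ at that point, which is too large for our purposes. We reduce the weight to a linear function of $\rho$ by splitting off tails of genus $3$. Sections \ref{five} and \ref{six} then connect all the possible limits through rational curves with ramphoid cusps.

We have not optimized the constant $2000$. We do not prove Theorem \ref{main}(i) in every genus: what is missing is Theorem \ref{irr} for the finitely many admissible triples with $-\rho>g/2000$.

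\smallskip
\noindent\textbf{Conventions.} Throughout,
$$a:=r+1,\qquad b:=g-d+r,\qquad c:=ab-g=-\rho.$$
Thus $2\leq a\leq b$, and admissibility reads $2\leq c\leq\min\{a-2,b-a+1\}$. Moduli spaces of curves are regarded as stacks, and their cohomology has rational coefficients. We use Grothendieck's connectedness theorem \cite[XIII, 2.1]{Gr} in this form: the zero set of $e$ functions on an irreducible analytic germ of dimension $N$ cannot be disconnected by removing a closed analytic subset of dimension $\leq N-e-2$. We also recall that the image of a normal variety under a proper map with connected fibers is unibranch.

\section{Non-divisorial components}\label{two}
The next result is due to Bruno and Sernesi \cite{BS} for curves with $W^{r+1}_d(C)=\emptyset$.

\begin{prop}\label{pure}
If $\rho(g,r,d)\geq0$, every point of $GP^r_{g,d}$ lies on a divisorial component of $GP_g$.
\end{prop}
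\begin{proof}
Suppose not. Then some $[C]\in GP^r_{g,d}$ has a smooth affine \'etale neighborhood $T$, of dimension $n=3g-3$, in which $GP_g$ has codimension $\geq2$. We may assume that the universal curve over $T$ has a section. On the relative Picard scheme $J\to T$ of degree $d$, cohomology is computed by a map of vector bundles $\phi:A\to B$ with $A^\vee\otimes B$ relatively ample \cite{FL}. In the bundle of lines in $\Hom(B,A)$ consider
$$P:=\{(L,[\tau])\,\vert\,\dim\ker\phi_L\geq a,\ \rk\tau\leq a,\ \phi_L\tau=0,\ \tau\phi_L=0\}.$$
It maps onto the relative $W^r_d$ with connected fibers. Since $\tau\in H^0(L)\otimes H^1(L)^\vee$, the Petri map gives $g$ sections of the relatively ample bundle $\oo_P(1)$. Their common zeros lie over $GP_g$, and one of them lies over $[C]$.

The pairs of matrices $(\phi,\tau)$ satisfying the four conditions above form a unibranch variety of dimension $\rk A\cdot\rk B$. Indeed, choosing an $a$-dimensional subspace of $\ker\phi$ and a $b$-dimensional quotient of $\mathrm{coker}\,\phi$ through which $\tau$ factors gives a resolution with connected fibers. Hence every component of $P$ has dimension $\geq n+g-1$, and no subset of dimension $\leq n+g-3$ disconnects $P$ locally.

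Let $P_1$ be a component dominating $T$. Its general fiber has dimension $g-1$, as it contains no common zero. Embed $P_1$ in $T\times\PP^N$ so that powers of our sections become linear forms. The $g$-tuples of linear forms with a common zero on a fiber of $P_1$ form a hypersurface in the smooth variety $T\times\C^{(N+1)g}$. So the common zeros of our sections on $P_1$ project to a set of pure codimension $1$ in $T$, which must be empty. In particular, all fibers of $P_1$ have dimension $\leq g-1$.

A non-dominant component has fibers of dimension $\geq g$, so it lies over $GP_g$. It therefore meets $P_1$ in dimension $\leq n+g-3$. It follows that dominant and non-dominant components are disjoint. Since there is a common zero over $[C]$, some connected component of $W^r_d(C)$ does not deform to the general curve. But $A^\vee\otimes B$ is ample and $\rho\geq0$, so every connected component contributes a class of positive degree to the intersection of the section $\phi$ with the determinantal cone \cite[Thm. 12.2]{Fu}. This contradicts conservation of number.
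\end{proof}

\begin{prop}\label{necessary}
Every non-divisorial component $Z$ of $GP_g$ lies in an admissible locus.
\end{prop}
\begin{proof}
By Proposition \ref{pure}, a general $[C]\in Z$ lies in no $GP^r_{g,d}$ with $\rho\geq0$. Hence $C$ carries a linear series $(L,V)$ of type $g^r_d$ with $d\leq g-1$ and $c>0$. Choose it with $a+b$ minimal. Then $c\geq2$ by Steffen's theorem. Fix a $b$-dimensional subspace $V'\subset H^0(\omega_C\otimes L^\vee)$. The kernel $R$ of the Petri map on $V\otimes V'$ has dimension $\geq c$.

If $c>b-a+1$, then $R$ contains a nonzero tensor of rank $<a$ (cf. \cite[Prop. 2.2]{LC}). Thus $[C]\in GP^{r-1}_{g,d}$, while $\rho(g,r-1,d)\geq0$ by minimality. Hence $c\leq b-a+1$, and in particular $d<g-1$.

Let $M_V$ be the kernel of $V\otimes\oo_C\to L$. The target of the natural map $R\otimes\oo_C\to M_V\otimes\omega_C\otimes L^\vee$ has rank $a-1$ and positive degree. If $c\geq a-1$, this map has a kernel at some point $p$. Then $(L(p),V)$ shows that $[C]\in GP^r_{g,d+1}$, while $\rho(g,r,d+1)\geq0$ by minimality. Hence $c\leq a-2$.
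\end{proof}

\section{Curves on $K3$ surfaces}\label{three}
In this section $(g,r,d)$ is admissible, and we prove the following.

\begin{prop}\label{k3}
There are a smooth curve $C$ of genus $g$ and a complete $g^r_d$, say $L$, such that $L$ and $\omega_C\otimes L^\vee$ are the only line bundles on $C$ with non-injective Petri map, and every nonzero element of $\ker\mu_{0,L}$ has rank $a$.
\end{prop}

By \cite[Cor. 2.9]{Mo} there is a $K3$ surface $S$ with $\Pic(S)=\Z H\oplus\Z D$ and
$$H^2=2a-4,\qquad D^2=2b-4,\qquad H\cdot D=(a-1)(b-1)+2-c\geq3(b-2)+3.$$
Set $\deg(xH+yD):=x+y$. If $xy<0$ and $|x+y|\leq1$, then $x^2+y^2\leq\frac52|xy|$, and so $(xH+yD)^2<-2$. Thus $\pm H$ and $\pm D$ are the only nonzero classes with $|\deg|\leq1$ and square $\geq-2$. After reflections and a change of sign, $\deg$ is therefore the degree with respect to an ample $\mathbb Q$-divisor, and $H,D$ are the only effective classes of degree $1$. Their members are integral, so they are base point free, with $h^0(H)=a$ and $h^0(D)=b$. A general $C\in|H+D|$ is smooth of genus $g$, and $L:=\oo_C(H)$ is a complete $g^r_d$.

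Stability will mean slope stability for $\deg$. Put $\sigma:=-\mathrm{ch}_2$. By \cite{Mu}, a stable sheaf $E$ of rank $e$ moves in a smooth symplectic moduli space of dimension
\begin{equation}\label{mukai}
c_1(E)^2+2e(\sigma(E)-e)+2\geq0.
\end{equation}
A nonzero globally generated torsion free sheaf $N$ with $H^2(N)=0$ has degree $\geq1$ and satisfies $h^0(N)>\rk N$. We call it \emph{minimal} if its degree is $1$. It is then stable, because its nonzero torsion free quotients have degree $\geq1$. Let $g_N\in\{a-1,b-1\}$ be the genus of $c_1(N)$. The universal extension of $N$ by $H^1(N)\otimes\oo_S$ is again minimal, so \eqref{mukai} gives
\begin{equation}\label{minimal}
r_Ns_N\leq g_N,\qquad\textrm{where } r_N:=\rk N+h^1(N),\quad s_N:=h^0(N)-\rk N.
\end{equation}
Moreover $\sigma(N)=r_N-s_N$. In particular $h^0(N)\leq g_N+1$ and $|\sigma(N)|\leq g_N-1$.

\begin{lem}\label{surj}
Let $Q\to N$ be a surjection of minimal sheaves with $c_1(Q)\neq c_1(N)$, and let $K$ be its kernel. Then $N$ is a line bundle, $r_Q=g_Q$ and $s_Q=1$. Furthermore, $K':=K/(H^0(K)\otimes\oo_S)$ is stable of rank $a-2$.
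\end{lem}
\begin{proof}
The sheaf $K$ is semistable of degree $0$. Hence $H^0(K)\otimes\oo_S$ is a saturated subsheaf, and $K'$ is semistable. From $h^0(K)\geq\rk Q+1-(g_N+1)$ we get $\rk K'\leq g_N-1$. Also $\rk K'\leq g_Q-1$. Therefore
$$\rk K'\leq a-2,\qquad\sigma(K')=\sigma(Q)-\sigma(N)\leq a+b-4.$$
Each stable factor of $K'$ has $c_1\in\Z(H-D)$, so it has $\sigma\geq0$ by \eqref{mukai}. Some factor has $c_1\neq0$. If $e$ is its rank and $\sigma'$ its value of $\sigma$, then \eqref{mukai} gives
$$e(\sigma'-e)\geq(a-2)(b-2)+2-c.$$
If $e\leq a-3$, the left side is at most $(a-2)(b-2)-(b-a+1)$. If $\sigma'\leq a+b-5$, it is at most $(a-2)(b-2)-(a-2)$. Both contradict admissibility. Hence $e=a-2$, $\sigma(Q)=g_Q-1$ and $\sigma(N)=1-g_N$. We conclude by \eqref{minimal}.
\end{proof}

\begin{lem}\label{primitive}
Let $C\in|H+D|$ be general. If $A$ and $\omega_C\otimes A^\vee$ are base point free and $\mu_{0,A}$ is not injective, then $A$ is $\oo_C(H)$ or $\oo_C(D)$.
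\end{lem}
\begin{proof}
The Lazarsfeld-Mukai bundle $E$ of $A$ sits in an exact sequence
$$0\to H^0(A)^\vee\otimes\oo_S\to E\to\omega_C\otimes A^\vee\to0.$$
It is globally generated, with $c_1(E)=H+D$ and $h^1(E)=h^2(E)=0$. As $C$ is general, $E$ is not simple \cite{La,Pa}. Choose a nonzero endomorphism $\varphi$ with $\det\varphi=0$. Let $N$ be its image and $Q$ its cokernel modulo torsion. Both are minimal, and $c_1(N)+c_1(Q)=H+D$.

\smallskip\noindent\emph{CASE A: $\varphi$ vanishes on $N$.} Then $Q$ surjects onto $N$. By Lemma \ref{surj}, $N$ is a line bundle and $h^0(E)-\rk E=h^0(N)$.

\smallskip\noindent\emph{CASE B: $\varphi$ does not vanish on $N$.} By stability, $E\simeq N\oplus Q$. Such bundles depend on at most $2(g_N-r_Ns_N)+2(g_Q-r_Qs_Q)$ parameters. The curve $C$ is determined by a point of a Grassmannian of dimension $(r_N+r_Q)(s_N+s_Q)$, and $\mathrm{Aut}(E)/\C^*$ acts freely on such points. Since $\dim|C|=g$, generality of $C$ gives
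$$(r_Q-r_N)(s_N-s_Q)\geq g+1-2g_N-2g_Q=(a-2)(b-2)+1-c.$$
Exchanging $N$ and $Q$ if necessary, both factors are positive. They are bounded by $g_Q-1$ and $g_N-1$, and both bounds are attained because $c\leq a-2$. Again $N$ is a line bundle and $h^0(E)-\rk E=h^0(N)$.

\smallskip
In both cases $N|_C\subset\omega_C\otimes A^\vee$, and the two line bundles have the same sections. They are equal because the second is base point free.
\end{proof}

\begin{proof}[Proof of Proposition \ref{k3}]
Let $R$ be the kernel of $H^0(H)\otimes H^0(D)\to H^0(H+D)$. Then $R=\Hom(Q,\oo_S(D))$, where $Q:=(H^0(H)^\vee\otimes\oo_S)/\oo_S(-H)$ is minimal of rank $a-1$. Apply Lemma \ref{surj} to the image of a nonzero $\varphi\in R$. It shows that $\varphi$ is surjective, and that $\ker\varphi$ is stable and has no sections. So the tensor $\varphi$ has rank $a$, and its factors in $H^0(D)$ have no common zero.

The kernels give a morphism from $\PP(R)$ to a moduli space of dimension $2(c-2)$. It contracts no line, since along a line the kernel has rank $a-2\geq2$ and degree $-1$. It is therefore finite. Its image is isotropic, because $\PP(R)$ carries no $2$-forms. Hence $\dim R\leq c-1$. As $h^0(H+D)=g+1$, equality holds and the multiplication map is onto.

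Thus $\ker\mu_{0,L}=R\oplus\C\tau$ for a general tensor $\tau$. The tensors of rank $<a$ have codimension $b-a+1\geq c$. Those whose factors in $H^0(D)$ have a common zero have codimension $\geq a-2\geq c$. So $\tau+R$ avoids both sets. Every nonzero element of $\ker\mu_{0,L}$ then has rank $a$, and neither of its two sets of factors has a common zero.

Now take a nonzero element of $\ker\mu_{0,A}$ for any $A$. If $A$ or $\omega_C\otimes A^\vee$ has a base point, move it to the other line bundle. This increases $h^0+h^1$, and gives an element of the kernel one of whose sets of factors has a common zero. By Lemma \ref{primitive} the process ends at $L$ or $\omega_C\otimes L^\vee$. By the previous paragraph, no point was moved.
\end{proof}

\section{Limits on curves with unibranch singularities}\label{four}
Until the end of the proof of Theorem \ref{irr} we assume $2\leq c\leq g/2000$, and we set
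$$h:=4c+1,\qquad k:=25h,\qquad\textrm{so that}\quad g\geq413h.$$
Let $\mathcal P$ be the stack of pairs $(X,\F)$, where $X$ is an integral projective curve of arithmetic genus $g$ and $\F$ is torsion free of rank one with $\chi(\F)=a-b$. We disregard scalar automorphisms when counting dimensions. Let $\W\subset\mathcal P$ be the locus where $h^0(\F)\geq a$. The locus $M^r_{g,d}$ is nonempty, as it contains the hyperelliptic curves. Fix a component $Z$ of it. By \cite{St}, $Z$ has codimension $\leq c$. Fix also an irreducible component $\ZZ$ of $\W$ whose smooth curves sweep out $Z$.

\begin{lem}\label{tail}
For every $(C,q)\in M_{g-h,1}$, the closure $\overline Z\subset\Mb_g$ contains a curve obtained by attaching a stable tail of genus $h$ to $C$ at $q$.
\end{lem}
\begin{proof}
We use three known facts.
\begin{itemize}
\item[(a)] If $g'\geq3c+1$, then $H^*(M_{g',n'})$ is the polynomial ring in the $\kappa$ and $\psi$ classes in degrees $\leq2c$ \cite{MW,Lo,Bo}.
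\item[(b)] A class on a smooth proper space that vanishes off a closed subset is a Gysin image from a resolution of that subset \cite[8.2.8]{De}.
\item[(c)] The relative dualizing sheaf of the universal stable curve has positive top self-intersection on every subvariety that meets a smooth fiber \cite[Thm. 0.4]{Ke}.
\end{itemize}
Replace $Z$ by a subvariety of codimension exactly $c$, and put $\alpha:=[\overline Z]\in H^{2c}(\Mb_g)$. By (c), $\alpha\cdot\kappa_{3g-3-c}>0$.

Call a component of a stable curve \emph{large} if its geometric genus $g'$ and its number $n'$ of branches of nodes satisfy $3g'+n'\geq3g-c$. Since $n'\leq2(g-g')$, this forces $g'\geq g-c$. So a large component is unique. Smoothing a node on it increases $3g'+n'$, hence the curves with a large component form an open set $U$. For dimension reasons, $\kappa_{3g-3-c}$ pulls back to zero on every boundary stratum outside $U$. By (b), $\alpha|_U\neq0$.

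Stratify $U$ by the type of the large component and of the connected components of its complement. Each stratum is a finite \'etale quotient of a product $\Gamma=M_{g',n'}\times\prod_j\Mb_{g_j,n_j}$. Add the strata in order of decreasing $3g'+n'$, and stop when the restriction of $\alpha$ first becomes nonzero. It is then the Gysin image of a class $\beta\neq0$ on the last stratum. Hence $\alpha|_\Gamma=\beta\prod(-\psi'-\psi'')$, where the product runs over the nodes on the large component. Each factor involves a $\psi$ class of $M_{g',n'}$, so $\alpha|_\Gamma\neq0$ by (a).

Therefore some K\"unneth component $\alpha'\in H^{\leq2c}(\Mb_{g',n'})$ of the pullback of $\alpha$ is the sum of a nonzero polynomial $P(\kappa,\psi)$ and of Gysin images from boundary divisors. Put $h':=g'-(g-h)\geq3c+1$, and let $j:M_{h',n'+1}\to\Mb_{g',n'}$ attach $(C,q)$ at the last point. Its image meets only one boundary divisor, whose normal bundle pulls back to $-\psi_{n'+1}$. So $j^*\alpha'\equiv P$ modulo $\psi_{n'+1}$, and $j^*\alpha'\neq0$ by (a). The family over $M_{h',n'+1}\times\prod\Mb_{g_j,n_j}$ thus meets $\overline Z$, and all its members have the required form.
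\end{proof}

We describe limit sheaves by points of the Sato Grassmannian. A \emph{lattice} is a vector subspace $F\subset\C((z))$ such that, for $N\gg0$,
$$z^N\C[[z]]\subset F\subset z^{-N}\C[[z]]\quad\textrm{and}\quad\dim F/z^N\C[[z]]=N.$$
The orders of its nonzero elements are the integers $i-\mu_i$, $i\geq0$, for a partition $\mu$ called the \emph{type} of $F$. The other integers are its \emph{gaps}. The \emph{weight} $|\mu|$ counts the pairs $i<j$ with $i$ an order and $j$ a gap, and $j-i\leq|\mu|$ for each such pair. The lattices of type $\mu$ form a Schubert cell $\Omega_\mu\simeq\C^{|\mu|}$, whose closure consists of the types $\nu\subset\mu$. The orthogonal $F^\perp$ under the residue pairing has orders $-1-j$, where $j$ runs over the gaps of $F$.

Suppose $F$ is a module over a subalgebra of $\C[[z]]$ of codimension $\delta$. If $\mu$ contains a $u\times v$ rectangle, there are $u$ orders all smaller than $v$ gaps. Their differences give at least $u+v-1$ gaps of the semigroup of the subalgebra. Hence
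\begin{equation}\label{stair}
\mu\subset(\delta,\delta-1,\ldots,1).
\end{equation}

Let $(X,\F)$ be a pair with unibranch singularities $q_i$ and normalization $C$. There is a unique line bundle $L$ on $C$, equal to $\F$ away from the $q_i$, in whose local trivializations the completed stalks $F_i$ of $\F$ are lattices. One has $\chi(L)=\chi(\F)$. The pair is determined by $(C,q_i,L)$, the local rings $\oo_i$ and the modules $F_i$. Each $F_i$ is defined up to the connected group $G$ generated by multiplication by units and changes of coordinate.

\begin{rem}\label{limits}
We will take limits in $\ZZ$ in two ways, always after a finite base change.

First, in a generically smooth one-parameter family one can contract a tail of genus $\delta$ of the central fiber to a unibranch singularity with $\delta$-invariant $\delta$ \cite[\S2]{Sm}. If the new fiber is integral, a line bundle on the general fiber has a flat torsion free limit on it.

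Second, the $\oo_i$ and $F_i$ vary in closed subsets of Grassmannians, so they have limits that give flat families of pairs. This also applies when the $q_i$ collide, and when $(C,L)$ degenerates to an integral curve with a torsion free sheaf, provided the $q_i$ tend to smooth points.
\end{rem}

The next lemma is the tool for lowering weights. The first-order obstruction in its proof is the one behind Keel's theorem \cite{Ke} that the relative dualizing sheaf is not semiample in characteristic zero. Let $\widehat M$ parametrize stable curves $(C,q_0,\ldots,q_s)$ of a fixed genus $\geq5$, with a $3$-jet of coordinate at $q_0$. Let $U$ be a small open set in the space of smooth curves $(C',q_0,\ldots,q_s,p)$ of genus three less, with such a jet. Attaching tails at $p$ embeds $U\times\Mb_{3,1}$ in $\widehat M$.

\begin{lem}\label{nofunctions}
If $f$ is holomorphic on a neighborhood of $U\times\Mb_{3,1}$ in $\widehat M$, its restriction to $U\times\Mb_{3,1}$ is locally constant.
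\end{lem}
\begin{proof}
The restriction is a function $f_0$ on $U$. Regard $df$ as a family $\phi$ of quadratic differentials on the universal curve, with poles at the $q_i$. Along $U\times\Mb_{3,1}$ it equals $df_0$ on $C'$ and vanishes on the tail. Near the node the universal curve is $zu=t$, where $z$ is a coordinate on $C'$. Write $\phi=\phi_0(z,u)(dz/z)^2$.

Suppose $\phi$ vanishes to order $\geq j$ on the divisor $z=0$ swept out by the tails. Its $j$-th coefficient is then a section $\sigma_j$ of
$$\omega_x^{j}\otimes\omega_y^2((j+2)\Delta)$$
on the square of the universal curve of genus $3$, where $x$ is the attaching point and $\Delta$ is the diagonal. On $\Delta$ this bundle is trivial, and $\sigma_j|_\Delta$ is, up to sign, the coefficient of $z^j$ in $\phi_0(z,0)$.

We claim that $\sigma_1=0$. If $\sigma_1|_\Delta\neq0$, the first jet of $-\sigma_1(x,y)/\sigma_1(y,x)$ along $\Delta$ is a holomorphic connection on the canonical bundle of a genus $3$ curve, which is absurd. So a nonzero $\sigma_1$ has as leading term a section of $\omega_x$, of $\omega_x^2$, or of $\omega_x\otimes\omega_y^2$. Restrict it to smooth and one-nodal plane quartics, whose complement has codimension $2$. By the residue formula we get a nonzero $SL_3$-covariant of ternary quartics, of degree $i$ and total order $i$, with $i=1,2,3$ respectively. In symbolic notation such a covariant involves $i$ symbols and $i$ brackets. This is impossible for $i\leq2$. For $i=3$ the only candidate is $(\alpha\beta\gamma)^3\alpha_x\beta_y\gamma_y$, which is zero because exchanging $\beta$ and $\gamma$ changes its sign.

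Thus $\sigma_2$ is defined, and we claim that $\sigma_2|_\Delta=0$. Otherwise, symmetrize $\sigma_2$ and take a square root near $\Delta$. This is a symmetric bidifferential with a double pole, so it defines a holomorphic family of projective connections over $M_3$. Subtracting the Bergman projective connection gives a holomorphic $1$-form on Teichm\"uller space. By the transformation law of the Bergman kernel and Rauch's formula \cite{Fa}, the mapping class group changes this form by a fixed nonzero multiple of the logarithmic differential of the automorphy factor of the Hodge line bundle. So the Hodge line bundle has a holomorphic connection. This is absurd, since $M_3$ contains complete curves and it has positive degree on them.

Hence $\phi_0(z,0)=O(z^3)$, that is, the quadratic differential $df_0$ on $C'$ is regular and zero at $p$. Regularity says that $f_0$ does not depend on $p$. Then neither does $df_0$, which therefore vanishes on an open subset of $C'$.
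\end{proof}

\begin{prop}\label{light}
There is an integer $\delta$, depending only on $g$ and $c$, with $h\leq\delta<13h$ and $g-\delta$ even, that has the following property. For every $(C,q)\in M_{g-\delta,1}$, the component $\ZZ$ contains a pair with normalization $C$, singular only at $q$, whose lattice has weight $\leq k$.
\end{prop}
\begin{proof}
Let $\Phi$ be an irreducible, closed, $G$-invariant set of lattices. Say that $(\Phi,s)$ \emph{holds} if, for every $(C,q_0,\ldots,q_s)\in M_{g-h-3s,s+1}$, the component $\ZZ$ contains a pair with normalization $C$, with unibranch singularities of $\delta$-invariants $h,3,\ldots,3$ at $q_0,\ldots,q_s$, and with $F_0\in\Phi$. By Remark \ref{limits}, it is enough to check this for general pointed curves, and $(\Phi,s)$ implies $(\Phi,s+1)$.

\smallskip\noindent\emph{STEP 1: $(\Phi,0)$ holds for some $\Phi$ of dimension $\leq4h-2$.}
By Lemma \ref{tail} and Remark \ref{limits}, there is an irreducible family of one-singularity pairs in $\ZZ$ that dominates $M_{g-h,1}$. Let $\Phi$ be the closure of the union of the $G$-orbits of their lattices. These pairs are smoothable, and smoothability is a local matter. Indeed, one can cut a neighborhood of the singular point out of a smoothing, trivialize the curve and the sheaf along its boundary annulus, and glue it into any other curve with a line bundle. So every $F\in\Phi$, placed on any $(C,q,L)$, gives a smoothable pair. These pairs lie in the boundary of the universal Picard stack, which has dimension $4g-3$. Hence $4(g-h)-2+\dim\Phi\leq4g-4$.

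\smallskip\noindent\emph{STEP 2: Suppose that $(\Phi,s)$ holds, and that the general type $\mu$ in $\Phi$ has at least two rows and two columns. Then $(\Phi',s+1)$ holds for a component $\Phi'$ of $\Phi\setminus\Omega_\mu$.}
We first define a regular function $f$ on $\Omega_\mu$. Suppose there are orders $i<j$ such that $i+1$ and $j+1$ are gaps. Take elements $z^i+\alpha z^{i+1}+\cdots$ and $z^j+\alpha'z^{j+1}+\cdots$ of $F$, and put $f:=\alpha'-\alpha$. Otherwise $\mu$ is a rectangle, and there are orders $i-1,i$ such that $i+1,i+2$ are gaps. Take elements $e_1,e_2$ of orders $i-1,i$, and let $f$ be the Schwarzian derivative of $e_2/e_1$ at $0$. In both cases $f$ is well defined, is invariant under units, and depends only on the $3$-jet of the coordinate. The substitution $z\mapsto z+\beta z^2$ in the first case, and $z\mapsto z+\beta z^3$ in the second, adds to $f$ a fixed nonzero multiple of $\beta$.

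Choose an irreducible family of pairs realizing $(\Phi,s)$ that is dominant and generically finite over $M_{g-h-3s,s+1}$. We may assume that $F_0\in\Omega_\mu$ for its general member. The average of $f(F_0)$ over the sheets is a rational function $\bar f$ on $\widehat M$, with the same transformation rule. By Lemma \ref{nofunctions}, on each fiber $\{(C',q_i,p,z)\}\times\Mb_{3,1}$ there is a point at which $\bar f$ is not regular. As $\widehat M$ is smooth, $\bar f\to\infty$ along some arc through this point, and the arc can be chosen to meet any given dense open set. Then $f(F_0)\to\infty$ on some sheet. Contract the tail and take the limit of that sheet. We get a pair in $\ZZ$ with $F_0\in\Phi\setminus\Omega_\mu$, as required.

\smallskip\noindent\emph{STEP 3: Conclusion.}
Step 2 lowers $\dim\Phi$. Hence for $s=4h-2$ and $s=4h-1$ some $(\Phi,s)$ holds in which all types are rows or columns. Choose $s$ so that $g-\delta$ is even, where $\delta:=h+3s$. By \eqref{stair}, the sum of the weights is at most $h+6s\leq k$.

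Now let all the $q_i$ tend to $q$. We check that the weight of the limit lattice is at most the sum of the weights. Fix a coordinate $z$ and a trivialization near $q$, and fix $e\gg0$. Consider the rational functions of $z$ that have degree $\leq e$, lie in $F_i$ at $q_i$, and have no other finite poles. They form a vector bundle of rank $e+1$ over the base of the degeneration. The Wronskian of a basis has at $q_i$ a pole of order at most the weight of $F_i$. On the central fiber the basis realizes all the orders $\leq e$ of the limit lattice, so there the order of the pole equals the weight. The claim follows.
\end{proof}

\section{Rational curves with ramphoid cusps}\label{five}
Let $L$ be a line bundle on a smooth curve $C$, with lattices $F_p$ at finitely many points. Let $\F$ be the sheaf of vector spaces of rational sections of $L$ that lie in the $F_p$ and are regular elsewhere. Then $H^1(\F)^\vee$ is the space of rational sections of $\omega_C\otimes L^\vee$ defined in the same way by the $F_p^\perp$. A \emph{relation} is a nonzero tensor
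$$\tau=\sum s_\alpha(x)t_\alpha(y)\in H^0(\F)\otimes H^1(\F)^\vee$$
that vanishes to order $\geq2$ on the diagonal of $C\times C$. In other words, it is killed by both the Petri map and the Gaussian map. We call $\F$ \emph{regular} if it has no relations.

We will meet two kinds of families of such sheaves: flat families of pairs, and families obtained from these by inserting varying lattices at smooth points. Given a family over a germ $T$, choose a coordinate $z$ and a trivialization near a smooth point $o$ where no lattice is placed. Reglue a disc around $o$ by $z\mapsto z+\sum_{j=1}^N\beta_jz^{-j}$, and reglue the sheaf by $\exp\sum_{j=1}^N\gamma_jz^{-j}$. This gives a family over $T\times B$, where $B$ is a small ball in $\C^{2N}$.

\begin{lem}\label{transverse}
Suppose that the central sheaf $\F$ is regular, with $\chi(\F)=a-b$ and $h^0(\F)\geq a$, and that $N$ is large. Then the germ of $\{h^0\geq a\}\subset T\times B$ is isomorphic over $T$ to the product of $T$ and a normal germ of codimension $ab$ in $B$. Nearby sheaves are regular.
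\end{lem}
\begin{proof}
Cohomology is computed by a matrix $\phi:T\times B\to\Hom(H^0(\F),H^1(\F))$ that vanishes at the origin. The transpose of its derivative along $B$ sends $\tau$, up to signs, to the residues at $o$ of $z^{-j}\sum s_\alpha t_\alpha$ and $z^{-j}\sum s'_\alpha t_\alpha$. By regularity this map is injective, once $N$ exceeds a bound that depends only on the genus and on the orders of the poles. So $\phi$ is a submersion along $B$. This is an open condition, and generic determinantal varieties are normal.
\end{proof}

\begin{rem}\label{follow}
The stack $\mathcal P$ is smooth at pairs whose curve has planar singularities \cite{FGS}. By the same computation, $\W$ is normal of dimension $3g-3-c$ at each such pair that is regular. Hence a connected family of regular pairs in $\W$ with planar singularities lies in $\ZZ$ as soon as it meets $\ZZ$.
\end{rem}

Put $n:=(g-\delta)/2$, so that $n\geq8k$. A ramphoid cusp has local ring
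$$\oo_w=\langle1,z^2+wz^3\rangle+z^4\C[[z]],\qquad w\in\C.$$
It is planar, with $\delta$-invariant $2$. By \eqref{stair}, its lattices lie in $\Omega:=\overline\Omega_{(2,1)}$. This is a normal threefold, namely a tangent hyperplane section of the Grassmannian of planes in $z^{-2}\C[[z]]/z^2\C[[z]]$. The free modules are those of type $(2,1)$, and the others have weight $\leq1$. Each lattice of type $(2,1)$ is a module over exactly one $\oo_w$.

Let $p_1,\ldots,p_n\in\C$ and $F=(F_1,\ldots,F_n)\in\Omega^n$. An \emph{$F$-relation} is a nonzero function
$$\tau=\frac{T(x,y)}{\prod(x-p_i)^2(y-p_i)^2}=\sum s_\alpha(x)t_\alpha(y),$$
where $T$ is a polynomial divisible by $(x-y)^2$, and where $s_\alpha\in F_i$ and $t_\alpha\in F_i^\perp$ at each $p_i$. No condition is imposed at infinity. We take the sum as short as possible, and set $\deg\tau:=\deg T-4n$. Let $I(\tau)$ be the set of $i$ such that the $s_\alpha$, and also the $t_\alpha$, span a space of dimension $\leq1$ modulo $(z-p_i)^2\C[[z-p_i]]$. If $i\notin I(\tau)$, then $\tau$ determines $F_i$.

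The next lemma holds for any $n\geq0$. Its proof is modelled on the Eisenbud-Harris proof of the Gieseker-Petri theorem \cite{EH1}.

\begin{lem}\label{chain}
If the $p_i$ are general, then $\deg\tau\geq2|I(\tau)|$ for every $F\in\Omega^n$ and every $F$-relation $\tau$.
\end{lem}
\begin{proof}
First, $\deg\tau\neq-1$. Indeed, $\Res_{z=\infty}\tau(x,z)\tau(z,y)\,dz=0$ by the residue theorem. If the top form of $\tau$ at infinity were $\sum c_ix^iy^{-1-i}$, this residue would have the nonzero top form $-\sum c_i^2x^iy^{-1-i}$.

We use induction on $n$, the case $n=0$ being clear. For a fixed set $I$, the existence of $F$ and $\tau$ with $I\subset I(\tau)$ and $\deg\tau<2|I|$ is a closed condition on the $p_i$. Suppose it always holds. If $I\neq\emptyset$, we may assume $n\in I$. Fix general $p_1,\ldots,p_{n-1}$, put $p_n=1/\epsilon$, and choose $F$ and $T$ algebraically in $\epsilon$. Let $T'$ and $T''$ be the limits, up to scale, of $T(x,y)$ and $T(x/\epsilon,y/\epsilon)$ as $\epsilon\to0$. If $v_j$ is the valuation of the degree $j$ part of $T$, the degrees in $T'$ minimize $v_j$ and those in $T''$ minimize $v_j-j$. So all degrees in $T''$ lie between $\deg T'$ and $\deg T$.

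The induction hypothesis applies to $T'$. Hence the degrees of the homogeneous parts of the Laurent polynomial $U:=T''/(xy)^{2n-2}$ lie in
$$[\,2|I|-2,\,2|I|+3\,]\ \textrm{ if }I\neq\emptyset,\qquad[0,2]\ \textrm{ if }I=\emptyset.$$
At the point $1$, the factors of $U/((x-1)^2(y-1)^2)$ lie in $F_*$ and $F_*^\perp$ for some $F_*\in\Omega$. Write $U=(x-y)^mU'$ with $m\geq2$ maximal. Let $U_e(\xi,\eta)$, of degree $e$, be the initial form of $U$ at $(1,1)$. We use twice that a Laurent polynomial with a nonzero root of multiplicity $j$ has at least $j+1$ terms. Applied to $U_e$, this shows that $U_e$ has at least $m+1$ monomials. Applied to $U'(x,x)$, it shows that $e-m\leq5$ if $I\neq\emptyset$, and $e-m\leq2$ if $I=\emptyset$.

\smallskip\noindent\emph{CASE A: $n\in I$.} In $U_e$ at most one exponent of $\xi$ is $<4$, and likewise for $\eta$. So $3\leq m+1\leq2+\max\{0,e-7\}$. This gives $e-m\geq6$, a contradiction.

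\smallskip\noindent\emph{CASE B: $I=\emptyset$.} At most two monomials of degree $e$ are missing from $U_e$. Let $A\subset\{0,1,2,3\}$ consist of the two $i$ for which $i-2$ is a gap of $F_*$, and let $A'$ be its complement. The monomial $\xi^i\eta^{e-i}$ is missing if $i\in A$ or $i\in A'+e-3$. This excludes $e=2$, where all three monomials are needed. For $e\geq3$ it forces $A=A'+e-3$. The type $(2,2)$ does not occur in $\Omega$, so $A=\{1,3\}$ and $e=4$. Thus $F_*$ has type $(2,1)$, and we may assume $U_4=(\xi^2-\eta^2)^2$.

Use the coordinates $x=\exp\xi$, $y=\exp\eta$, and the form $d\eta$ for the residue pairing. After multiplying $F_*$ by a suitable $\exp(u\xi)$, and $F_*^\perp$ by $\exp(-u\eta)$, we have, modulo terms of order $\geq2$,
$$F_*=\langle\xi^{-2}+\theta\xi,\ 1+\beta\xi\rangle,\qquad F_*^\perp=\langle\eta^{-2}-\beta\eta^{-1}-\theta\eta,\ 1\rangle.$$
Put $V:=\exp(u(\xi-\eta))\,U/x$. Its factors lie in $\sinh^2(\xi/2)F_*$ and $\sinh^2(\eta/2)F_*^\perp$. Since $V_4=(\xi^2-\eta^2)^2$, its next Taylor term has the form
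$$V_5=\lambda\xi^5-\beta\xi^4\eta-2\beta\xi^3\eta^2+\lambda'\eta^5.$$
The degrees of $U/x$ are $-1,0,1$, so $\partial^3V=\partial V$ for $\partial:=\partial_\xi+\partial_\eta$. Hence $\partial^3V_5=0$, that is, $(\xi-\eta)^3$ divides $V_5$. This gives $5\lambda'=5\beta$ and $25\lambda'=9\beta$, so $\beta=0$. The factors $s(\xi)$ of $V$ therefore satisfy
\begin{equation}\label{conditions}
s'(0)=0,\qquad s'''(0)=6\theta s(0).
\end{equation}
The factors $t(\eta)$ satisfy the same conditions with $-\theta$.

These factors are exponential polynomials, with exponents in $u+\Z$ and $-u+\Z$ respectively. The \emph{width} of one of them is the difference of its extreme exponents. In each of the two spans choose a basis, $s_i$ and $t_j$, with distinct lowest exponents and distinct highest exponents. Write $V=\sum c_{ij}s_it_j$. Extreme terms cannot cancel, so the widths of $s_i$ and $t_j$ add up to at most $2$ whenever $c_{ij}\neq0$. Also $V$ has rank $\geq3$, because $V_4$ has rank $3$. By \eqref{conditions}, a nonzero $s$ with exponents among $\alpha\pm\frac12$ exists only if
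\begin{equation}\label{cubic}
\alpha^3-\alpha/4+3\theta=0.
\end{equation}

If no $s_i$ or $t_j$ has width $0$, then all have width $1$. So \eqref{cubic} has three distinct roots congruent modulo $\Z$. This is impossible, since its roots satisfy $\sum_{i<j}(\alpha_i-\alpha_j)^2=3/2$.

If some width is $0$, then \eqref{conditions} gives $\theta=0$ and $u\in\Z$. By \eqref{cubic} and \eqref{conditions}, the only factors of width $\leq1$ are then the constants. So $V$ has rank $\leq2$, again a contradiction.
\end{proof}

From now on the $p_i$ are general and fixed. Put $L:=\oo_{\PP^1}((a-b-1)\infty)$. Let $\Sigma\subset\Omega^n$ be the closed set of those $F$ for which there is a lattice $F_\infty$ at infinity, of weight $\leq k$, such that the sheaf defined by $(L,F,F_\infty)$ is not regular.

\begin{lem}\label{small}
One has $\dim\Sigma<7k/2$.
\end{lem}
\begin{proof}
The lattice $F_\infty$ depends on at most $k$ parameters; fix it. As $F$ runs over the projective variety $\Omega^n$, the relations sweep out a closed subset of a projective space. Expand them at infinity, in topological bases of $F_\infty$ and $F_\infty^\perp$ with distinct orders. The product of the basis elements of orders $i$ and $-1-j$ has degree $j-i-1$. So at most $k$ of these products have degree $\geq0$, and all have degree $<k$.

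By Lemma \ref{chain}, the coefficients of these products are linear forms with no common zero on our closed subset. The subset therefore has dimension $<k$. The same lemma gives $|I(\tau)|<k/2$, so the $F$ that admit a given relation form a set of dimension $<3k/2$.
\end{proof}

\begin{prop}\label{regular}
The component $\ZZ$ contains a regular pair whose normalization is $\PP^1$, and whose singularities are ramphoid cusps at $p_1,\ldots,p_n$ and a unibranch point at infinity with a lattice of weight $\leq k$.
\end{prop}
\begin{proof}
For any $w\in\C^n$, let $(C,q)$ in Proposition \ref{light} tend to the rational curve with local rings $\oo_{w_i}$ at the $p_i$, marked at infinity. By Remark \ref{limits}, $\ZZ$ contains a pair of the required form, except perhaps for regularity. Choose an irreducible family of such pairs that dominates $\C^n$. Let $j$ be the number of $F_i$ that are not free in its general member $\F$.

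The Wronskian of a basis of $H^0(\F)$ is a nonzero rational section of a line bundle of degree $-h^0(\F)h^1(\F)$ on $\PP^1$. Its poles are bounded by the weights. Hence
\begin{equation}\label{plucker}
h^0(\F)\,h^1(\F)\leq\textrm{the sum of the weights}.
\end{equation}
This gives $2n<ab\leq3n-2j+k$. A free $F_i$ determines $w_i$, so the image of our family in $\Omega^n$ has dimension at least
$$n-j>(n-k)/2\geq7k/2.$$
By Lemma \ref{small} it is not contained in $\Sigma$.
\end{proof}

The last ingredient is a Bertini-type statement. We regard the points of $\Omega$ as planes in $\C^4$, and put $M:=2n+a-b$. Note that $M\geq2a$ and $M>k$, because $a+b\leq2+ab/2$. Note also that
\begin{equation}\label{room}
3n-ab=n-\delta-c\geq7k/2+2.
\end{equation}

\begin{lem}\label{connected}
For every linear map $\phi:\C^M\to(\C^4)^n$, the set
$$W_\phi:=\{F\in\Omega^n\,\vert\,\dim\phi^{-1}(F_1\oplus\cdots\oplus F_n)\geq a\}$$
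is nonempty. It is connected, and remains so after removing any closed subset of dimension $\leq3n-ab-2$.
\end{lem}
\begin{proof}
Consider the triples $(\phi,V,F)$ with $\dim V=a$ and $\phi(V)\subset\bigoplus F_i$. They form a vector bundle $\mathcal I$ over $G(a,M)\times\Omega^n$, which is normal of dimension $4nM+3n-ab$. Stratify its fiber square over the space of maps by $j:=\dim V\cap V'$ and $e_i:=\dim F_i\cap F'_i$. The $i$-th component of $\phi$ must satisfy $4a-je_i$ linear conditions. So the part with $j=0$ is irreducible of dimension $4nM+2(3n-ab)$.

The conditions $e_i=1$ and $e_i=2$ have codimension $1$ and $3$ in $\Omega^2$. The condition on $j$ has codimension $j(M-2a+j)$. Hence the part with $j=1$ is smaller by at least $M-2a+1>0$. For $j\geq2$ it is smaller by at least
$$j(M-2a+j)-n(2j-3)=3n-j(a+b-j)\geq3n-ab>0.$$
It follows that $\mathcal I$ dominates the space of maps and has irreducible general fiber. By Stein factorization all its fibers are nonempty and connected. The variety of pairs $(\phi,F)$ is the image of $\mathcal I$ under a proper map with connected fibers, so it is unibranch. Grothendieck's theorem gives the last assertion.
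\end{proof}

\section{The Gieseker-Petri locus in large genus}\label{six}

\begin{proof}[Proof of Theorem \ref{irr}]
The case $c=1$ is \cite{EH2,St}, so let $c\geq2$. We show that $\ZZ$ contains a family of regular pairs that does not depend on $Z$.

Let $\mathcal N$ be the irreducible stack of triples $(Y,(p_i),\mathcal L)$, where $Y$ is smooth of genus $\delta$, the $p_i$ are $n$ distinct points, and $\mathcal L$ is a line bundle with $\chi(\mathcal L)=a-b$. Inserting lattices $F_i\in\Omega$ at the $p_i$ gives sheaves $\mathcal L(F)$, parametrized by an $\Omega^n$-bundle over $\mathcal N$. Let $\W^+$ be the locus where $h^0(\mathcal L(F))\geq a$. If all the $F_i$ have type $(2,1)$, then $\mathcal L(F)$ is a line bundle on a unique curve with ramphoid cusps at the $p_i$, and so it defines a point of $\mathcal P$.

\smallskip\noindent\emph{STEP 1: Smoothing the point at infinity.}
Take the regular pair $(X,\F)$ of Proposition \ref{regular}, with lattices $F^0\in\Omega^n$ and $F_\infty$. Choose a disc $\Delta\to\ZZ$ centered at it whose other curves are smooth. Take a circle in $\PP^1$ that separates $\infty$ from the $p_i$, and trivialize the family of curves and sheaves near it. Glue the part near $\infty$ of the fiber over $t$ to the other part of the fiber over $t'$. This is a family over $\Delta^2$ whose diagonal is the given one.

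Apply Lemma \ref{transverse}, with $o$ on the side of the $p_i$. The part $t\neq0$ of the germ $\{h^0\geq a\}\subset\Delta^2\times B$ is connected, and consists of regular pairs with planar singularities. By Remark \ref{follow} it lies in $\ZZ$.

Now set $t'=0$ and $T:=\Delta\times B$. Over $T$ the cusps and their lattices are constant. Normalizing the cusps gives a family $(Y,(p_i),\mathcal L)$ over $T$, in which $Y$ is smooth for $t\neq0$. For large $N$ the resulting map $T\cap\{t\neq0\}\to\mathcal N$ is a submersion, because the regluings span $H^1(T_Y(-\sum p_i))$ and $H^1(\oo_Y)$. Let $\W_T\subset T\times\Omega^n$ be the locus where $h^0(\mathcal L(F))\geq a$.

Each $F_i^0$ is a limit of free modules over the same ring \cite{AIK}. Apply Lemma \ref{transverse} and Remark \ref{follow} again, over the product of $\Delta$ and an arc of such modules. We find points of $\W_T$, arbitrarily close to $(0,F^0)$, that have $t\neq0$, have all $F_i$ of type $(2,1)$, are regular, and define points of $\ZZ$.

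\smallskip\noindent\emph{STEP 2: Only one irreducible component of $\W_T$ meets the fiber $\W_0$ over $0\in T$.}
On the central curve, $\mathcal L(2\sum p_i)$ has Euler characteristic $M>k$. By \eqref{plucker} its $H^1$ vanishes. So $\W_0=W_\phi$, where $\phi$ evaluates its sections on $\sum4p_i$. Likewise, after shrinking $T$, the set $\W_T$ is a degeneracy locus of expected codimension $ab$. Every component of $\W_T$ that meets $\W_0$ thus meets it in dimension $\geq3n-ab$. By Lemma \ref{small} and \eqref{room}, it meets $\W_0\setminus\Sigma$. This set is connected by Lemma \ref{connected}, and $\W_T$ is normal along it by Lemma \ref{transverse}. The claim follows.

\smallskip\noindent\emph{STEP 3: Conclusion.}
By properness, the component found in Step 2 coincides with $\W_T$ over a neighborhood of $0$. Its part with $t\neq0$ is irreducible, so it maps into one irreducible component $\mathcal D$ of $\W^+$. Thus $\W^+=\mathcal D$ over a nonempty analytic open subset of $\mathcal N$, where the fibers are nonempty by Lemma \ref{connected}. So $\mathcal D$ is the only component of $\W^+$ that dominates $\mathcal N$. In particular it does not depend on $Z$.

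Let $\mathcal D^\circ\subset\mathcal D$ be the open set where the sheaf is regular and all the $F_i$ have type $(2,1)$. It is connected, and by Step 1 its image in $\W$ meets $\ZZ$. By Remark \ref{follow}, $\ZZ$ is the unique component of $\W$ that contains this image. Hence $\ZZ$, and with it $Z$, is unique. Finally $\dim Z\leq\dim\ZZ=3g-3-c$, and Steffen's theorem gives equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion of (ii) is Proposition \ref{necessary}. Let $(g,r,d)$ be admissible, and let $C$ be as in Proposition \ref{k3}. Take an arc $C_t$ in $GP_g$ with $C_0=C$. After a base change there are line bundles $A_t$ of degree $\leq g-1$ and nonzero tensors $\tau_t\in\ker\mu_{0,A_t}$. Once rescaled, these tend to a nonzero element of $\ker\mu_{0,A_0}$. So $A_0=L$, and $\tau_t$ has rank $\geq a$ for small $t$. Hence $GP_g=M^r_{g,d}$ near $[C]$, and $M^r_{g,d}$ contains a component of $GP_g$. Theorem \ref{irr} completes the proof of (ii).

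The curve $C$ lies in no other admissible locus. Indeed, such a locus would have the same $d$ and a smaller $r$, and would give an element of $\ker\mu_{0,L}$ of rank $<a$. So the admissible loci are distinct. Lastly, admissibility gives
$$g=ab-c\geq(c+2)(2c+1)-c=2(c+1)^2.$$
If $g\geq2\cdot10^6$, then $c<\sqrt{g/2}\leq g/2000$ for every admissible triple, and (i) follows from (ii).
\end{proof}

\end{document}
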